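\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ind}{\mathbf 1}

\title[Coalescence beyond the exponent $1/3$]{Coalescence of geodesics beyond the exponent $1/3$ and smoothness of the limit shape in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study first-passage percolation on $\ZZ^2$ with independent weights drawn from an absolutely continuous law having an exponential moment. With no hypothesis on the limit shape, we show that any two geodesics between two given boxes of side $h$ differ in at most $k$ edges, outside an event of probability $hk^{-\kappa+o(1)}$, where $\kappa=126/377>1/3$. The bound does not depend on the relative position of the boxes. Dembin, Elboim and Peled had obtained the exponent $1/8$, assuming that the limit shape has more than $32$ extreme points.

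The same exponent $\kappa$ is obtained in the Benjamini--Kalai--Schramm midpoint problem and in the highways and byways problem, where the previous exponents were $1/16$ and $1/8$.

Along the way we prove that, for all these weight distributions, the limit shape has a differentiable boundary with a H\"older continuous normal.
\end{abstract}

\maketitle

\section{Introduction}

First-passage percolation, introduced by Hammersley and Welsh \cite{HW}, turns a lattice into a random metric space by giving its edges random lengths. Accounts of the theory can be found in \cite{Kesten,ADH}.

We work on the square lattice. Its edges carry independent weights $(t_e)$ with a common distribution $G$ on $[0,\infty)$. The passage time of a path $p$, and the passage time between two vertices, are
\[
T(p):=\sum_{e\in p}t_e,\qquad T(u,v):=\inf_{p:\,u\to v}T(p).
\]
If $G$ has no atoms then, almost surely, the infimum is attained by exactly one path, the \emph{geodesic} $\gamma(u,v)$. This paper is about the speed at which geodesics with nearby endpoints merge.

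\subsection{Results}

Our standing assumptions, in force in every statement below, are
\begin{gather}
\EE[e^{at_e}]<\infty\quad\text{for some }a>0,\tag{EXP}\label{EXP}\\
G\text{ is absolutely continuous}.\tag{ABS}\label{ABS}
\end{gather}
Under them, $\mu(x):=\lim_n\EE[T(0,\lfloor nx\rfloor)]/n$ is a norm on $\RR^2$ with the symmetries of the lattice. Its unit ball is the \emph{limit shape} \cite{CD,Kesten}. Let $\|\cdot\|$ be the $\ell_1$ norm, let $\Lambda_h:=[-h,h]^2\cap\ZZ^2$, and set
\[
\alpha:=\frac1{250},\qquad \kappa:=\frac{1+2\alpha}{3+4\alpha}=\frac{126}{377}>\frac13 .
\]

\subsubsection{Coalescence of geodesics}

In our main result, $\triangle$ denotes the symmetric difference of edge sets.

\begin{thm}\label{thm:main}
There is $C>0$, depending only on $G$, such that for all $y\in\ZZ^2$ and all integers $h\ge1$, $k\ge2$,
\[
\PP\Big(\exists\,u,u'\in\Lambda_h\ \ \exists\,v,v'\in y+\Lambda_h:\ |\gamma(u,v)\triangle\gamma(u',v')|>k\Big)\le \frac{Ch\log^Ck}{k^{\kappa}} .
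\]
\end{thm}

Dembin, Elboim and Peled \cite[Theorem 1.1]{DEP} bounded the same probability by $Chk^{-1/8}\log^2\|y\|$, for $h=\|y\|^{1/8-\epsilon}$ with $0<\epsilon\le 1/17$, provided that the limit shape has more than $32$ extreme points. Theorem~\ref{thm:main} removes this hypothesis and raises the lower bound on the coalescence exponent from $1/8$ to $\kappa$. It is also uniform in $y$. For instance, for all $n$ and all $h\ge2$,
\[
\PP\big(|\gamma(0,(n,0))\triangle\gamma(0,(n,h))|>h^4\big)\le Ch^{-1/3},
\]
which answers the question posed in \cite[Section 1.4.1]{DEP}.

\subsubsection{The influence of edges}

The midpoint problem of Benjamini, Kalai and Schramm \cite{BKS} asks how likely a geodesic is to visit a given vertex far from its endpoints.

\begin{thm}\label{thm:midpoint}
There is $C>0$, depending only on $G$, such that for all $u,v,z\in\ZZ^2$ with $\Delta:=\min\{\|u-z\|,\|v-z\|\}\ge2$,
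\[
\PP\big(z\in\gamma(u,v)\big)\le \frac{C\log^C\Delta}{\Delta^{\kappa}} .
\]
\end{thm}

The exponent in \cite[Theorem 1.2]{DEP} is $1/16$, for limit shapes with more than $40$ extreme points. Summing Theorem~\ref{thm:midpoint} over a transversal segment shows that, in every direction, a geodesic of length $n$ has transversal fluctuations at least $n^{\kappa-o(1)}$.

\subsubsection{Highways and byways}

Let $\mathcal T_n$ be the set of vertices which lie on $\gamma(0,x)$ for some $x$ with $\|x\|_\infty\ge n$. The next bound was known with exponent $1/8$ and with $\mathcal T_{4n}$ in place of $\mathcal T_{2n}$ \cite[Theorem 1.4]{DEP}.

\begin{thm}\label{thm:highways}
There is $C>0$, depending only on $G$, such that for all $n\ge2$,
\[
\EE\left[\frac{|\mathcal T_{2n}\cap\Lambda_n|}{|\Lambda_n|}\right]\le\frac{C\log^Cn}{n^{\kappa}} .
\]
\end{thm}

\subsubsection{Smoothness of the limit shape}

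The three theorems above rest on the following regularity result.

\begin{thm}\label{thm:smooth}
The norm $\mu$ is differentiable on $\RR^2\setminus\{0\}$. There is $C>0$, depending only on $G$, such that
\[
\|\nabla\mu(x)-\nabla\mu(y)\|\le C\|x-y\|^{\alpha}\qquad\text{whenever }\|x\|=\|y\|=1 .
\]
\end{thm}

In particular the limit shape is never a polygon, so the limit shape hypotheses of \cite{DEP} always hold.

\subsection{Disjoint geodesics}

A \emph{crossing} of a vertical slab, or of a rectangle, is a path inside it which joins the left side to the right side and has no other vertex on these sides. Theorems~\ref{thm:main}--\ref{thm:highways} are deduced from a bound on the number of disjoint crossings that are geodesics.

\begin{prop}[Disjoint geodesics]\label{prop:disjoint}
Let $A\ge1$. There are $C,c>0$, depending only on $G$ and $A$, such that the following holds for every integer $k\ge2$ with probability at least $1-Ce^{-c\log^2k}$. Every family of pairwise vertex-disjoint geodesics which are crossings of $[0,k]\times[-Ak,Ak]$ has at most $Ck^{1-\kappa}\log^{10}k$ members.
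\end{prop}

\subsection{Overview of the proofs}

Suppose that many disjoint geodesics join two intervals of length $r$ at distance $k$. They cut out many disjoint regions of area at most $kr$, each containing many paths of nearly optimal time. By correlation inequalities, each of these regions would probably contain such a path in a fresh environment as well. Shifting the weights in a region changes its passage time by about $\sqrt{k/r}$ and barely changes the law. If $\sqrt{k/r}$ exceeds the cost of moving an endpoint by $r$, then each region has probability at least $1/2$ of beating a very high quantile of the optimal time. The regions are independent, so there cannot be many of them. The trivial bound on the cost, of order $r$, would give Proposition~\ref{prop:disjoint} with exponent $1/3$. Theorem~\ref{thm:smooth} gives a smaller cost, and hence the exponent $\kappa$.

Theorem~\ref{thm:smooth} also shows that a geodesic leaves its endpoints inside a cone, on all scales. Geodesics between vertical translates of two points are therefore ordered. Few consecutive pairs of them can be disjoint, and translation invariance converts this into Theorems~\ref{thm:main} and~\ref{thm:midpoint}.

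For Theorem~\ref{thm:smooth}, cut the lattice between two columns and slide the right part by one unit. This preserves the law of the weights and moves the endpoint of a geodesic by one unit. For a suitable endpoint, the expected effects of sliding up and sliding down almost cancel. We prove that, in the direction of a near-corner, a slide usually alters the geodesic only close to the cut. The effects of many well-separated slides then add up, and still almost cancel. This is incompatible with a near-corner.

\subsection{Discussion and open problems}

\subsubsection{Coalescence and the influence of edges}

The midpoint problem was solved, without a rate, by Damron and Hanson \cite{DH} for differentiable limit shapes and by Ahlberg and Hoffman \cite{AH} in general. Ahlberg, Hanson and Hoffman \cite{AHH} showed that highways have zero density. The first unconditional power laws for explicit distributions are those of \cite{DEP}. Alexander \cite{Alex23} obtained sharp exponents under unverified curvature and fluctuation hypotheses. The recent preprint \cite{OAI1} rules out bigeodesics by a qualitative argument.

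For the transversal fluctuations of the geodesic between two given points, the best lower bound known to us has exponent $1/3$. It goes back to Licea, Newman and Piza \cite{LNP}; see also \cite{DEP2}. The larger exponents in \cite{LNP} concern other notions of wandering.

\subsubsection{Limit shape properties}

A preprint of OpenAI \cite{OAI2} proves that $\mu$ is differentiable for Gamma weights, and notes that the midpoint estimate of \cite{DEP} then applies to these weights. It also proves strict convexity for exponential weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the differentiability argument to directed last-passage percolation with general weights, and expect the same extension in first-passage percolation. These theorems give no modulus of continuity for the gradient. We need such a modulus both for the uniformity in $y$ and to pass the exponent $1/3$, and we obtain it by a different argument.

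\subsubsection{Origin of the methods}

From \cite{DEP} we take the perturbation of the weights through a Gaussian representation and the use of Harris' inequality after conditioning on a geodesic. The sealed blocks of Section~\ref{sec:close} are a variant of their attractive intervals. The scale $\sqrt{k/r}$ originates with Wehr and Aizenman \cite{WA}. Basu, Hoffman and Sly \cite{BHS} bounded the number of disjoint geodesics in a solvable model by combining thin regions with the van den Berg--Kesten inequality. Independent trials in parallel strips, and the average of two supporting functionals at a corner, also appear in \cite{OAI2}. Shears were used to prove differentiability in continuum models by Bakhtin and Dow \cite{BD}, and shears of lattice columns were used in a special model by Hassler \cite{Hassler}. The chaining in Section~\ref{sec:geometry} follows Newman \cite{Newman}, with gradients in place of directions.

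\subsubsection{The optimal exponent}

The predicted exponent in Theorems~\ref{thm:main}--\ref{thm:highways} is $2/3$, as found for coalescence in exactly solvable models \cite{BSS}. We do not reach it. The value of $\alpha$ has not been optimized, and any $\alpha\le1$ in Theorem~\ref{thm:smooth} yields the exponent $(1+2\alpha)/(3+4\alpha)$ by the same proofs. Thus even a Lipschitz gradient would give only $3/7$.

\subsection{Reader's guide}

Section~\ref{sec:disjoint} collects basic tools and proves Proposition~\ref{prop:disjoint}. Section~\ref{sec:main} deduces Theorems~\ref{thm:main}--\ref{thm:highways}. Each of these two sections uses one consequence of Theorem~\ref{thm:smooth}, and both consequences are derived in Section~\ref{sec:geometry}. Theorem~\ref{thm:smooth} is proved in Section~\ref{sec:smooth}, which relies only on Sections~\ref{sec:basic} and~\ref{sec:perturb}.

\section{Proof of the disjoint geodesics proposition}\label{sec:disjoint}

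\subsection{Basic lemmas}\label{sec:basic}

Paths are self-avoiding, while walks need not be. The number of edges of a path $p$ is $|p|$, and \emph{column $i$} is $\{i\}\times\ZZ$. The constants $C,c>0$ may change from line to line. They depend only on $G$, and on $A$ when it is present.

Each argument below takes place at a scale $k$, which we may assume to be large. We put
\[
\lambda:=\lceil\log^2k\rceil
\]
and write $a\lesssim b$ for $a\le C\lambda^Cb$. An event has \emph{overwhelming probability} if it fails with probability at most $Ce^{-c\lambda}$. This property survives intersections of polynomially many events.

We use three known estimates, valid for $x\in\ZZ^2\setminus\{0\}$, $t\ge0$ and $j\ge1$:
\begin{gather}
\PP\big(|T(0,x)-\EE T(0,x)|\ge t\|x\|^{1/2}\big)\le Ce^{-ct},\label{eq:conc}\\
\mu(x)\le\EE T(0,x)\le\mu(x)+C\|x\|^{1/2}\log(2\|x\|),\label{eq:alex}\\
\PP\big(\text{some path $p$ from $0$ has }|p|\ge j\text{ and }T(p)<cj\big)\le Ce^{-cj}.\label{eq:kesten}
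\end{gather}
See \cite[Theorem 1.1]{DHS}, \cite[Theorem 3.2]{Alex97} and \cite[Proposition 5.8]{Kesten}, respectively. We also use two inequalities for independent weights. By Harris' inequality \cite{Harris}, an increasing event and a decreasing event are non-positively correlated. By the BK inequality \cite{BK,AGH}, the probability that a decreasing event $F$ has $j$ witnesses on pairwise disjoint edge sets is at most $\PP(F)^j$.

As in \cite[Section 2.3]{DEP}, write $t_e=\varphi(X_e)$, where $X=(X_e)$ are independent standard Gaussian variables and $\varphi$ is increasing. By \eqref{ABS}, the distribution function $F_G$ is differentiable at $\varphi(x)$ for almost every $x$. As $F_G\circ\varphi$ is the Gaussian distribution function, the chain rule gives $\varphi'>0$ almost everywhere. Hence we can fix $c_0>0$ such that, with probability at least $1-10^{-3}$,
\[
\varphi(X_e+t)\ge\varphi(X_e)+c_0t\qquad\text{for all }t\in[0,1].
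\]
An edge with this property is called \emph{responsive}.

\begin{lem}\label{lem:basic}
Let $\Omega_k$ be the event that for all $x,y\in\Lambda_{k^2}$:
\begin{enumerate}
\item[(B1)] every edge at $x$ has weight at most $\lambda$;
\item[(B2)] $|T(x,y)-\mu(y-x)|\le\lambda\|y-x\|^{1/2}$;
\item[(B3)] every path $p$ from $x$ with $|p|\ge\lambda$ has $T(p)\ge c|p|$, and at least half of its edges are responsive.
\end{enumerate}
Then $\Omega_k$ has overwhelming probability. On $\Omega_k$ we also have, for $x,y\in\Lambda_{k^2}$ and $a\ge0$:
\begin{enumerate}
\item[(B4)] every path $p$ from $x$ to $y$ with $T(p)\le T(x,y)+a$ has $|p|\le C(\|x-y\|+a+\lambda^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The probability that some path of length $j$ from $x$ has fewer than $j/2$ responsive edges is at most $4^j2^j10^{-3j/2}\le e^{-j}$. Combine this with \eqref{EXP}, \eqref{eq:conc}--\eqref{eq:kesten} and a union bound. Property (B4) follows from (B2) and (B3).
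\end{proof}

\subsection{Perturbing the weights}\label{sec:perturb}

We will replace $X$ by $X+\tau$, where $\tau=\tau_0\ind_W$ for a finite edge set $W$ and some $\tau_0\in[0,1]$. No weight decreases. Moreover, if $X\in\Omega_k$, then
\begin{equation}\label{eq:gain}
\text{each path $p\subset W$ in $\Lambda_{k^2}$ with $|p|\ge\lambda$ is slowed down by at least }c_0\tau_0|p|/2 .
\end{equation}
For deterministic $\tau$, the total variation distance between shifted Gaussian measures gives
\begin{equation}\label{eq:TV}
|\PP(X+\tau\in F)-\PP(X\in F)|\le\|\tau\|_2\qquad\text{for every event }F.
\end{equation}
In Section~\ref{sec:smooth} we also need a perturbation that depends on a geodesic.

\begin{lem}\label{lem:adaptive}
Fix $u,v\in\ZZ^2$. For each path $p$ from $u$ to $v$, let $\tau(p)\ge0$ be a finitely supported function on the edges which vanishes on $p$. Put $\tau:=\tau(\gamma(u,v))$. Then for every event $F$,
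\[
\PP(X\in F)\le\PP(X+\tau\in F)+\EE\min\big\{1,\ |\langle\tau,X\rangle|+\|\tau\|_2^2\big\}.
\]
\end{lem}

\begin{proof}
Let $B_p$ be the set of environments $X$ in which $p$ is the unique geodesic from $u$ to $v$ and $X+\tau(p)\notin F$. Raising weights off $p$ keeps $p$ the unique geodesic. The sets $B_p+\tau(p)$ are therefore pairwise disjoint subsets of $F^c$, and
\[
\PP(X\notin F)\ge\sum_p\PP\big(X\in B_p+\tau(p)\big)=\EE\Big[\ind_{X+\tau\notin F}\,e^{-\langle\tau,X\rangle-\|\tau\|_2^2/2}\Big].
\]
It remains to use $e^{-\xi}\ge1-\min\{1,|\xi|\}$.
\end{proof}

\subsection{Main steps}

For a path $p$ from $x$ to $y$, let $\bar T(p):=T(p)-\mu(y-x)$. Similarly, let $\bar T(x,y):=T(x,y)-\mu(y-x)$. The next lemma is proved in Section~\ref{sec:geometry}.

\begin{lem}\label{lem:endpoints}
Let $1\le r\le k^\kappa$. With overwhelming probability,
\[
|\bar T(x,y)-\bar T(x',y')|\le C\lambda\, r^{(1+\alpha)/(1+2\alpha)}
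\]
for all vertices $x,x'\in\{0\}\times[-Ak,Ak]$ and $y,y'\in\{k\}\times[-Ak,Ak]$ with $\|x-x'\|,\|y-y'\|\le r$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:disjoint}]
Put $r:=\lfloor k^\kappa/\lambda^3\rfloor$ and $s:=\lambda^2r^{(1+\alpha)/(1+2\alpha)}$. Since $\frac{1+\alpha}{1+2\alpha}+\frac12=\frac1{2\kappa}\ge1$,
\begin{equation}\label{eq:rs}
s\sqrt{r/k}\le1/\lambda .
\end{equation}
Partition each vertical side of the rectangle into at most $Ck/r$ intervals of length at most $r$. Let $I$ be an interval on the left and $J$ an interval on the right. The variable $Z:=\min_{x\in I,y\in J}\bar T(x,y)$ has no atoms, so there is a number $q=q(I,J)$ with $\PP(Z>q)=e^{-\lambda}$. By Lemma~\ref{lem:endpoints}, with overwhelming probability,
\begin{equation}\label{eq:threshold}
\bar T(x,y)\le q(I,J)+s\qquad\text{for all $I,J$ and all $x\in I$, $y\in J$.}
\end{equation}
For a set $W$ of edges of the rectangle, let $Z(W)\ge Z$ be the minimum of $\bar T(p)$ over paths $p\subset W$ from $I$ to $J$. Call $W$ \emph{fast} for $(I,J)$ if $\PP(Z(W)\le q+s)>3/4$. This is a deterministic property of $W$.

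\smallskip
\emph{Step 1: for given $(I,J)$, there are no $2\lambda$ pairwise disjoint fast sets of size at most $kr$.}
Let $W$ be fast with $|W|\le kr$, and take $\tau:=\frac{2s}{c_0k}\ind_W$. Then $\|\tau\|_2\le C/\lambda$ by \eqref{eq:rs}. Every path from $I$ to $J$ has at least $k$ edges. So, by \eqref{eq:gain}, on $\Omega_k$ the perturbation increases $Z(W)$ by at least $s$. By \eqref{eq:TV},
\[
\PP(Z(W)\le q)\ge\tfrac34-\|\tau\|_2-\PP(\Omega_k^c)\ge\tfrac12 .
\]
Disjoint sets $W$ give independent variables $Z(W)$. If there were $2\lambda$ such sets, we would get $e^{-\lambda}=\PP(Z>q)\le4^{-\lambda}$, which is false.

\smallskip
\emph{Step 2: regions that contain many geodesics are fast.}
For vertex-disjoint crossings $p,p'$, let $W(p,p')$ be the set of edges of the rectangle with both endpoints strictly between $p$ and $p'$. Fix $x,x'\in I$ and $y,y'\in J$. Consider disjoint crossings $p$ from $x$ to $y$ and $p'$ from $x'$ to $y'$ for which $W(p,p')$ is not fast. Let $F_{p,p'}$ be the event that $W(p,p')$ contains $\lambda$ edge-disjoint paths from $I$ to $J$, each with $\bar T\le q+s$. By the BK inequality, $\PP(F_{p,p'})\le(3/4)^\lambda$.

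Condition on the weights of $p\cup p'$. The event $\{\gamma(x,y)=p,\ \gamma(x',y')=p'\}$ is increasing in the remaining weights. The event $F_{p,p'}$ depends only on those weights and is decreasing. By Harris' inequality,
\[
\PP\big(\gamma(x,y)=p,\ \gamma(x',y')=p',\ F_{p,p'}\big)\le(3/4)^\lambda\,\PP\big(\gamma(x,y)=p,\ \gamma(x',y')=p'\big).
\]
Sum over $p,p'$ and then over the polynomially many choices of endpoints. Together with \eqref{eq:threshold}, this shows that the following has overwhelming probability: for all $(I,J)$, whenever $\lambda+2$ disjoint geodesic crossings join $I$ to $J$, the set $W$ between the lowest and the highest of them is fast for $(I,J)$.

\smallskip
\emph{Step 3: counting.}
On this event, take $N$ disjoint geodesic crossings and order them from bottom to top. Form $\lfloor N/(\lambda+2)\rfloor$ groups of $\lambda+2$ consecutive crossings. The sets $W$ of different groups are disjoint, so at most $Ck/r$ of them have more than $kr$ edges. Both endpoints move upwards along the family. Hence the pair $(I,J)$ containing them takes at most $Ck/r$ values, and it is constant in all but $Ck/r$ groups. Each remaining group has a fast set of size at most $kr$. By Step~1, there are at most $2\lambda$ such groups for each value of $(I,J)$. Thus $N\le C\lambda^2k/r\le C\lambda^5k^{1-\kappa}$.
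\end{proof}

\section{Proof of the main theorems}\label{sec:main}

For $j=1,2,3$ define the cone $\cC_j:=\{x\ne0:|\partial_2\mu(x)|\le j\,\partial_1\mu(x)\}$. The following proposition is proved in Section~\ref{sec:geometry}.

\begin{prop}\label{prop:cone}
There is $\rho\ge1$, depending only on $G$, such that
\[
\{x\ne0:|x_2|\le x_1\}\subset\cC_1\subset\cC_2\subset\cC_3\subset\{x:|x_2|\le\rho x_1\}.
\]
Every direction close enough to $\cC_1$ belongs to $\cC_2$. If $j\in\{1,2\}$ and $v-u\in\cC_j$, then with overwhelming probability, uniformly in $u$ and $v$,
\[
z-u,\ v-z\ \in\ \cC_{j+1}\cup\{x:\|x\|\le\lambda^3\}\qquad\text{for all }z\in\gamma(u,v).
\]
\end{prop}

We also use the standard ordering of geodesics. A crossing divides a slab into a closed upper region and a closed lower region, whose intersection is the crossing. Let $\gamma,\gamma'$ be geodesic crossings of a slab, and write $\gamma\prec\gamma'$ if both endpoints of $\gamma'$ are above the corresponding endpoints of $\gamma$. Then $\gamma'$ lies in the upper region of $\gamma$, because an excursion below $\gamma$ would give two geodesics with the same endpoints. Likewise $\gamma$ lies in the lower region of $\gamma'$. Consequently,
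\begin{equation}\label{eq:sandwich}
\text{if }\gamma\prec\gamma'\prec\gamma'',\text{ then every common vertex of $\gamma$ and $\gamma''$ lies on }\gamma'.
\end{equation}
A path that passes from the left of a slab to its right contains a crossing. We call the first such crossing its \emph{core}.

\subsection{Coalescence of geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to bound the probability that some symmetric difference exceeds $C_1k$, for a large constant $C_1$. We may assume that $h\le k^\kappa$ and, by symmetry, that $|y_2|\le y_1$. If $y_1\le10k$, the bound follows from (B4). So let $y_1>10k$, and take cores in the slab $[h,y_1-h]\times\RR$.

Put $H:=\lceil(2\rho+2)h\rceil+\lambda^3$ and $N:=\lfloor k/H\rfloor$. For $0\le j\le N$, let $w^j:=(0,(4j-2)H)$ and let $\gamma_j$ be the core of $\gamma(w^j,y+w^j)$. Apply Proposition~\ref{prop:cone} to these geodesics, and to $\gamma(u,v)$ for all $u\in\Lambda_h$ and $v\in y+\Lambda_h$; note that $v-u\in\cC_2$. With overwhelming probability, the heights of the two endpoints of $\gamma_j$ differ by less than $H$ from $(4j-2)H$ and $y_2+(4j-2)H$. Those of the core of $\gamma(u,v)$ differ by less than $H$ from $0$ and $y_2$. Thus
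\begin{equation}\label{eq:order}
\gamma_0\prec\text{core of }\gamma(u,v)\prec\gamma_1\prec\dots\prec\gamma_N .
\end{equation}
On the same event, all vertices of the $\gamma_j$ in the columns $h,\dots,h+k$ have height in $[-Ak,Ak]$, for a constant $A$.

For $0\le j<N$, let $E_j$ be the event that $\gamma_j$ and $\gamma_{j+1}$ have no common vertex in these columns. By \eqref{eq:sandwich}, $\gamma_j$ then has no common vertex there with any $\gamma_i$, $i>j$. The cores $\gamma_j$ for which $E_j$ occurs, stopped on reaching column $h+k$, are thus disjoint geodesic crossings of $[h,h+k]\times[-Ak,Ak]$. The events $E_j$ are translates of each other, so Proposition~\ref{prop:disjoint} gives
\[
N\,\PP(E_0)=\EE\sum_{j<N}\ind_{E_j}\lesssim k^{1-\kappa}.
\]
Hence $\PP(E_0)\lesssim hk^{-\kappa}$.

By \eqref{eq:sandwich} and \eqref{eq:order}, outside an event of probability $\lesssim hk^{-\kappa}$, all the geodesics $\gamma(u,v)$ share a vertex $z$ with $\|z\|\le Ck$. By symmetry, they also share a vertex $z'$ with $\|z'-y\|\le Ck$. Then each $\gamma(u,v)$ contains $\gamma(z,z')$, and its other edges lie in $\gamma(u,z)\cup\gamma(z',v)$. By (B4), applied around $0$ and around $y$, this union has at most $C_1k/2$ edges with overwhelming probability.
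\end{proof}

\subsection{The midpoint problem}

\begin{proof}[Proof of Theorem~\ref{thm:midpoint}]
By symmetry we may take $z=0$ and $v-u\in\cC_1$. We work at scale $k:=\lfloor\Delta/(1+\rho)\rfloor$. If $-u\notin\cC_2$ or $v\notin\cC_2$, the bound follows from Proposition~\ref{prop:cone}. So assume $-u,v\in\cC_2$. In particular $-u_1,v_1\ge k$.

For $0\le j\le N:=\lfloor k/\lambda^3\rfloor$, put
\[
w^j:=(0,3j\lambda^3),\qquad\gamma_j^-:=\gamma(u+w^j,w^j),\qquad\gamma_j^+:=\gamma(w^j,v+w^j).
\]
Work on the event that the conclusion of Proposition~\ref{prop:cone} holds for all these geodesics. Each of them meets the column of an endpoint only within distance $\lambda^3$ of that endpoint. The cores of the $\gamma_j^+$ in $[0,v_1]\times\RR$ are therefore ordered according to $j$, and so are the cores of the $\gamma_j^-$ in $[u_1,0]\times\RR$.

Let $\mathcal J$ be the set of $j$ with $w^j\in\gamma(u+w^j,v+w^j)$. For $j\in\mathcal J$ this geodesic equals $\gamma_j^-\cup\gamma_j^+$. Let $i<j$ be in $\mathcal J$. Suppose that $\gamma_i^-,\gamma_j^-$ share a vertex $a$ and that $\gamma_i^+,\gamma_j^+$ share a vertex $b$. Then $w^j\in\gamma(a,b)\subset\gamma_i^-\cup\gamma_i^+$, which is impossible because $\|w^j-w^i\|>\lambda^3$. So any two consecutive members of $\mathcal J$ have disjoint cores on the left or on the right.

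As in the previous proof, \eqref{eq:sandwich} and Proposition~\ref{prop:disjoint}, applied over $[-k,0]$ and over $[0,k]$, show that with overwhelming probability each alternative occurs $\lesssim k^{1-\kappa}$ times. By translation invariance,
\[
(N+1)\,\PP(0\in\gamma(u,v))=\EE|\mathcal J|\lesssim k^{1-\kappa}.\qedhere
\]
\end{proof}

\subsection{Long geodesics from the origin}

\begin{proof}[Proof of Theorem~\ref{thm:highways}]
We work at scale $n$. For $\|x\|_\infty\ge2n$, let $a(x)$ be the last vertex of $\gamma(0,x)$ in $\Lambda_n$. If $\gamma(a(x),x)$ and $\gamma(a(x'),x')$ share a vertex $w$, then $a(x)=a(x')$, since both are the last vertex of $\gamma(0,w)$ in $\Lambda_n$. Each $\gamma(a(x),x)$ contains a crossing of $[n,2n]\times[-2n,2n]$, up to a rotation of the lattice. By Proposition~\ref{prop:disjoint}, with overwhelming probability $a(x)$ takes $\lesssim n^{1-\kappa}$ values. The geodesics $\gamma(0,a(x))$ cover $\mathcal T_{2n}\cap\Lambda_n$, and on $\Omega_n$ each has at most $Cn$ edges.
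\end{proof}

\section{From smoothness of the limit shape to the geometry of geodesics}\label{sec:geometry}

In this section we deduce Lemma~\ref{lem:endpoints} and Proposition~\ref{prop:cone} from Theorem~\ref{thm:smooth}. By that theorem and homogeneity,
\begin{equation}\label{eq:taylor}
\mu(x+w)\le\mu(x)+\nabla\mu(x)\cdot w+C\|w\|^{1+\alpha}\|x\|^{-\alpha}\qquad(x\ne0,\ w\in\RR^2).
\end{equation}
Recall that $\nabla\mu(y)\cdot z\le\mu(z)$ for all $z$, with equality at $z=y$. Use this with $z=x+w$ in \eqref{eq:taylor}, where $w$ points along $\nabla\mu(y)-\nabla\mu(x)$ and has norm $c\|x\|\,\|\nabla\mu(y)-\nabla\mu(x)\|^{1/\alpha}$. We obtain
\begin{equation}\label{eq:dual}
\|\nabla\mu(x)-\nabla\mu(y)\|\le C\left(\frac{\mu(x)-\nabla\mu(y)\cdot x}{\|x\|}\right)^{\alpha/(1+\alpha)}\qquad(x,y\neq0).
\end{equation}

\begin{lem}\label{lem:chain}
Let $y\in\ZZ^2\setminus\{0\}$. With overwhelming probability, uniformly in $y$, every vertex $z\ne0$ of $\gamma(0,y)$ satisfies
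\[
\|\nabla\mu(z)-\nabla\mu(y)\|\le C\left(\frac{\log^2(k+\|z\|)}{\|z\|^{1/2}}\right)^{\alpha/(1+\alpha)}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:conc}, \eqref{eq:alex} and a union bound, with overwhelming probability
\[
|T(w,w')-\mu(w'-w)|\le\|w-w'\|^{1/2}\log^2(k+\|w\|+\|w'\|)\qquad\text{for all }w,w'\in\ZZ^2 .
\]
Set $z^0:=z$. Let $z^{j+1}$ be the first vertex of $\gamma(0,y)$ after $z^j$ whose norm is $2\|z^j\|$, or $y$ if there is none, and stop on reaching $y$. Since $z^j\in\gamma(0,z^{j+1})$ and $\|z^{j+1}\|\le2\|z^j\|$,
\[
\mu(z^j)-\nabla\mu(z^{j+1})\cdot z^j\le\mu(z^j)+\mu(z^{j+1}-z^j)-\mu(z^{j+1})\le C\|z^j\|^{1/2}\log^2(k+\|z^j\|).
\]
Apply \eqref{eq:dual} to $z^j,z^{j+1}$ and sum over $j$, using $\|z^j\|=2^j\|z\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
If $x'$ is the image of $x$ under a lattice reflection, then $\nabla\mu(x)\cdot(x-x')\ge0$. The two diagonal reflections, and the continuity of $\nabla\mu$, give the first inclusion. The reflection in the vertical axis gives $\partial_1\mu(x)\le0$ when $x_1\le0$. As $\nabla\mu$ never vanishes, $\cC_3$ meets the unit circle in a compact subset of $\{x_1>0\}$. This yields $\rho$.

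On $\cC_2$ we have $\partial_1\mu\ge c$. Hence, for $j\in\{1,2\}$, if $y\in\cC_j$ and $\|\nabla\mu(x)-\nabla\mu(y)\|$ is below a small constant, then $x\in\cC_{j+1}$. This proves the second assertion. It also proves the third, by Lemma~\ref{lem:chain} applied from each endpoint, because the bound in that lemma tends to $0$ as $k\to\infty$, uniformly in $\|z\|\ge\lambda^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:endpoints}]
By symmetry and the triangle inequality, it suffices to bound $\bar T(x',y)-\bar T(x,y)$ from above. Let $R:=\lceil2r^{(2+2\alpha)/(1+2\alpha)}\rceil$, so that $2r\le R\le k$. Pick $z\in\gamma(x,y)$ with $\|z-x\|=R$. By (B2) and \eqref{eq:taylor},
\[
T(x',y)-T(x,y)\le T(x',z)-T(x,z)\le\nabla\mu(z-x)\cdot(x-x')+Cr^{1+\alpha}R^{-\alpha}+C\lambda R^{1/2}.
\]
By convexity, $\mu(y-x')-\mu(y-x)\ge\nabla\mu(y-x)\cdot(x-x')$. Subtract, and apply Lemma~\ref{lem:chain} to all the geodesics $\gamma(x,y)$. With overwhelming probability,
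\[
\bar T(x',y)-\bar T(x,y)\le Cr(\lambda R^{-1/2})^{\alpha/(1+\alpha)}+Cr^{1+\alpha}R^{-\alpha}+C\lambda R^{1/2}.
\]
Each of the three terms is at most $C\lambda r^{(1+\alpha)/(1+2\alpha)}$.
\end{proof}

\section{Smoothness of the limit shape}\label{sec:smooth}

In this section we prove Theorem~\ref{thm:smooth}. Let $f(t):=\mu(1,t)$, a convex function.

\begin{prop}\label{prop:corner}
Let $M$ be a power of $2$, large enough in terms of $G$, and let $L:=M^{250}$. If $t_-,t_+\in[-3,3]$ and $t_+-t_-=1/(2L)$, then any subgradients of $f$ at $t_-$ and $t_+$ differ by less than $2/M$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Subgradients are monotone in $t$. The proposition thus shows that $f$ is differentiable on $[-2,2]$ and that $f'$ is H\"older continuous there with exponent $1/250$. Now use $\mu(x)=x_1f(x_2/x_1)$ for $x_1>0$, and the symmetries of the lattice.
\end{proof}

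For the rest of the section, suppose that the conclusion of Proposition~\ref{prop:corner} fails for a large $M$. Set
\[
K:=M^4,\qquad\eta:=M^{-6},\qquad d:=M^{70},\qquad\ell:=M^{102},\qquad m:=M^{230},\qquad n:=L^3 .
\]
We work at scale $k=n$, so $\lesssim$ hides only powers of $\log M$. No constant will depend on $t_\pm$.

\subsection{A near-corner keeps the geodesic straight}

A subgradient $a$ of $f$ at $t$ gives the subgradient $(f(t)-at,a)$ of $\mu$ at $(1,t)$. So there are $\nu^\pm\in\RR^2$ with $\nu^\pm\cdot x\le\mu(x)$ for all $x$, with equality at $(1,t_\pm)$, and with
\[
\delta:=\tfrac12(\nu_2^+-\nu_2^-)\in[1/M,C].
\]
The affine function $t\mapsto(\nu^+-\nu^-)\cdot(1,t)$ is non-positive at $t_-$ and non-negative at $t_+$. Let $\theta\in[t_-,t_+]$ be its zero, and define
\[
x^\perp:=x_2-\theta x_1,\qquad D(x):=\mu(x)-\tfrac12(\nu^++\nu^-)\cdot x .
\]
Then $(\nu^+-\nu^-)\cdot x=2\delta x^\perp$ and $D(1,t_\pm)=\delta|t_\pm-\theta|$. Since $\mu(x)\ge\max_\pm\nu^\pm\cdot x$ and $D$ is convex,
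\begin{equation}\label{eq:D}
D(x)\ge\delta|x^\perp|\quad\text{for all }x,\qquad D(1,t)\le\frac{\delta}{2L}\quad\text{for }t\in[t_-,t_+].
\end{equation}
The function $D$ is Lipschitz and positively homogeneous, and $D(x)+D(-x)=2\mu(x)$. Therefore
\begin{equation}\label{eq:D2}
D(x)\le\frac{\delta x_1}{L}+C|x^\perp|\quad\text{if }x_1\ge0,\qquad D(x)\ge c|x_1|-C|x^\perp|\quad\text{if }x_1\le0 .
\end{equation}

Let $v=(n,s)$ be any vertex with $s/n\in[t_-,t_+]$, and let $\gamma:=\gamma(0,v)$. On $\Omega_n$ we have $|\gamma|\le Cn$. Take $N\ge1$ disjoint subpaths of $\gamma$, oriented along $\gamma$, with displacements $x^1,\dots,x^N$. They cut $\gamma$ into at most $2N+1$ pieces. Apply (B2) to each piece and to $\gamma$, and use the Cauchy--Schwarz inequality and $D\ge0$. This gives
\begin{equation}\label{eq:budget}
\sum_{j=1}^ND(x^j)\le D(v)+C\lambda\sqrt{Nn}\le\delta L^2+C\lambda\sqrt{Nn}.
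\end{equation}
In particular $D(z),D(v-z)\le2\delta L^2$ for $z\in\gamma$. By \eqref{eq:D} and \eqref{eq:D2},
\begin{equation}\label{eq:range}
-CL^2\le z_1\le n+CL^2\qquad\text{for all }z\in\gamma .
\end{equation}

Call a vertex $z\in\gamma$ \emph{$(a,b)$-steep} if some $z'\in\gamma$ has $|z_1-z_1'|\le a$ and $|(z-z')^\perp|\ge b$.

\begin{lem}\label{lem:steep}
On $\Omega_n$, for all $\lambda^2\le b\le a$, the number of $(a,b)$-steep vertices is
\[
\lesssim n\left(\frac{M^2a}{b^2}+\frac{a}{Lb}\right).
\]
\end{lem}

\begin{proof}
Each steep vertex is an endpoint of a subpath whose displacement $x$ has $|x_1|\le a$ and $|x^\perp|\ge b$. By (B4), this subpath has at most $C(a+|x^\perp|)\le C(a/b)|x^\perp|$ vertices. By the Vitali covering lemma for intervals, some $N$ of these subpaths are disjoint and cover at least a third of their union. Let $\Sigma\ge Nb$ be the sum of their values of $|x^\perp|$. There are at most $C(a/b)\Sigma$ steep vertices. By \eqref{eq:D} and \eqref{eq:budget}, $\delta\Sigma\le\delta L^2+C\lambda\sqrt{\Sigma n/b}$. Hence $\Sigma\lesssim n/L+M^2n/b$.
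\end{proof}

For $0\le i\le n$, let $P_i$ and $P_i^*$ be the first and the last vertex of $\gamma$ in column $i$. A \emph{detour} is a path $\pi$ which joins two distinct vertices $u,w\in\gamma$, shares no edge with $\gamma$, and satisfies
\[
T(\pi)\le T(u,w)+2\lambda K .
\]
Every subpath of a detour satisfies the same inequality with respect to its own endpoints. We aim to show that long detours are rare.

In the next two subsections, $R$ is a power of $2$ with $L/M^2\le R\le n$. A \emph{window} is one of the $n/R$ intervals $J=[jR,(j+1)R]\subset[0,n]$ with $j\in\ZZ$.

\subsection{Detours cannot stay close to the geodesic}\label{sec:close}

Let $0\le i\le n-m$. We refer to the slab $[i,i+m]\times\RR$ as \emph{block $i$}. Let $\cQ_i$ be the set of its crossings which
\begin{itemize}
\item start within distance $3d$ of $P_i$ and end within distance $4d$ of $P^*_{i+m}$, and
\item for at least $m/2$ values of $j\in[i,i+m]$, visit column $j$ within distance $3d$ of $P_j$.
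\end{itemize}
Let $t_i$ be the passage time of the part of $\gamma$ between $P_i$ and $P^*_{i+m}$. Say that block $i$ is \emph{sealed} if every path of $\cQ_i$ that shares no edge with $\gamma$ has passage time greater than $t_i+8\lambda d$.

On $\Omega_n$, the passage time between the endpoints of a path of $\cQ_i$ is at most $t_i+7\lambda d$, by (B1). Since $2K\le d$,
\begin{equation}\label{eq:sealed}
\text{on $\Omega_n$, if block $i$ is sealed then no subpath of a detour belongs to }\cQ_i .
\end{equation}

\begin{lem}\label{lem:close}
Let $J$ be a window. With probability at least $1-C\eta$, at least $\eta R/4$ of the blocks with $[i,i+m]\subset J$ are sealed.
\end{lem}

\begin{proof}
Let $\hat T_i(x,y)$ be the passage time using only edges of block $i$. Define the deterministic function $\psi_i(x,y,t):=\PP(\hat T_i(x,y)\ge t)$ and the random variable $U_i:=\psi_i(P_i,P^*_{i+m},t_i)$. We claim that
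\begin{equation}\label{eq:U}
\PP(U_i\le2\eta)\le2\eta .
\end{equation}
Resample the edges of block $i$, and let $T'$ and $\hat T_i'$ be the new passage times. The parts of $\gamma$ before $P_i$ and after $P^*_{i+m}$ use no resampled edge. So $T'(0,v)\ge T(0,v)$ implies $\hat T_i'(P_i,P^*_{i+m})\ge t_i$, and
\[
U_i\ge\PP\big(T'(0,v)\ge T(0,v)\mid X\big).
\]
Given the weights outside the block, $T(0,v)$ and $T'(0,v)$ are independent with the same law. The right side is the upper tail function of this law evaluated at a sample from it, so it stochastically dominates a uniform variable on $[0,1]$. This proves \eqref{eq:U}. There are between $3R/4$ and $R$ blocks in $J$. By Markov's inequality, the event $\mathcal U$ that $U_i>2\eta$ for at least $R/2$ of them has probability at least $1-8\eta$.

Now fix a path $p\subset\Lambda_{Cn}$ from $0$ to $v$, and fix its weights. Define $P_j$, $P_j^*$, $\cQ_i$, $t_i$, $U_i$, $\mathcal U$ and sealed blocks with $p$ in place of $\gamma$. Only the property of being sealed depends on the weights off $p$, and we give these weights their product law. We show that block $i$ is then sealed with probability at least $U_i-\eta$.

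This probability is at least $\PP(Z>t_i+8\lambda d)$, where $Z$ is the infimum of the passage times over $\cQ_i$ in an entirely fresh environment. On $\Omega_n$ we have $\hat T_i(P_i,P^*_{i+m})\le Z+7\lambda d$, by connecting along the sides of the block. Let $W$ be the set of edges within horizontal distance $\lambda$ and vertical distance $4d$ of some $P_j$, $i\le j\le i+m$. Let $\tau:=(\lambda^2d/m)\ind_W$. Then $|W|\le C\lambda md$ and
\[
\|\tau\|_2\lesssim\sqrt{d^3/m}=M^{-10}.
\]
A path of $\cQ_i$ passes near $P_j$ in $m/2$ columns, and at least $m/(6\lambda)$ of these are pairwise more than $2\lambda$ apart. So it contains $m/(6\lambda)$ disjoint subpaths of length $\lambda$ inside $W$. By \eqref{eq:gain}, on $\Omega_n$ the perturbation increases $Z$ by at least $c_0\lambda^2d/12>15\lambda d$. By \eqref{eq:TV},
\[
\PP(Z>t_i+8\lambda d)\ge U_i-\PP(\Omega_n^c)-\|\tau\|_2\ge U_i-\eta .
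\]

Suppose that $\mathcal U$ holds. The number of sealed blocks in $J$ then has mean at least $\eta R/2$. Blocks $i$ and $i'$ are sealed independently when $|i-i'|>m$, so the variance is at most $2m+1$ times the mean. By Chebyshev's inequality, fewer than $\eta R/4$ blocks are sealed with probability at most $Cm/(\eta R)\le\eta$.

This last event is decreasing in the weights off $p$, while $\{\gamma=p\}$ is increasing in them. Harris' inequality, applied conditionally on the weights of $p$, gives
\[
\PP\big(\gamma=p,\ \mathcal U,\ \text{fewer than $\eta R/4$ blocks in $J$ are sealed}\big)\le\eta\,\PP(\gamma=p).
\]
Sum over $p$, and recall that $\gamma\subset\Lambda_{Cn}$ with overwhelming probability.
\end{proof}

\subsection{Detours cannot stay far from the geodesic}

Partition $\ZZ^2$ into \emph{tiles}
\[
\{z:\ j\ell/2\le z_1<(j+1)\ell/2,\ \ j'd\le z^\perp<(j'+1)d\},\qquad j,j'\in\ZZ .
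\]
A tile is \emph{visited} if it contains a vertex of $\gamma$. By Lemma~\ref{lem:steep}, on $\Omega_n$,
\begin{equation}\label{eq:irregular}
\text{the number of $(\ell,d)$-steep vertices is }\lesssim nM^{-36}.
\end{equation}
Cut $\gamma$ into pieces of $\ell$ vertices, the last one possibly shorter. A piece containing a vertex that is not $(\ell,d)$-steep meets at most $C$ tiles, and any piece meets at most $C\ell/d$ tiles. So, on $\Omega_n$,
\begin{equation}\label{eq:tiles}
\text{the number of visited tiles is }\lesssim n/\ell+nM^{-36}/d\lesssim n/\ell .
\end{equation}

For a window $J$ with left endpoint $j$, define the parallelogram
\[
Q_J:=\{z\in\ZZ^2:\ z_1\in J,\ |(z-P_j)^\perp|\le RM^{-32}\}.
\]
The \emph{base} of an edge is its left or lower endpoint. Let $W_J$ be the set of edges whose base lies in $Q_J$ and in no visited tile. This set is determined by $\gamma$ and contains no edge of $\gamma$. Let $F_J$ be the event that some detour contains at least $\eta R/(75\lambda)$ disjoint subpaths of length $\lambda$ inside $W_J$.

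\begin{lem}\label{lem:far}
We have $\sum_J\PP(F_J)\lesssim\eta n/R$, where the sum runs over all windows.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:adaptive} with $\tau^J:=\tau_0\ind_{W_J}$, where
\[
\tau_0:=\frac{\lambda^2K}{\eta R}\lesssim\frac{M^{10}}R .
\]
The perturbation changes neither $\gamma$, nor $W_J$, nor the passage times between vertices of $\gamma$. If $X\in\Omega_n$, then by \eqref{eq:gain} every path with $\eta R/(75\lambda)$ disjoint subpaths of length $\lambda$ in $W_J$ is slowed down by at least $c_0\lambda^2K/150>2\lambda K$. Such a path is not a detour afterwards. Hence $X+\tau^J\notin F_J$ on $\Omega_n$.

It remains to bound the error term. First, $|W_J|\le CR^2M^{-32}$, so $\|\tau^J\|_2^2\lesssim M^{-12}$. Next, consider the sets of edges with base in $\{z\in\Lambda_{n^2}:z_1\in I,\ z^\perp\in I'\}$, for intervals $I$ and $I'$. There are polynomially many such sets $E$. With overwhelming probability, each satisfies $|\sum_{e\in E}X_e|\le\lambda|E|^{1/2}$.

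The sum of $X_e$ over $W_J$ equals the sum over the edges based in $Q_J$, minus the sums corresponding to the intersections of $Q_J$ with visited tiles. If $N_J$ visited tiles meet $Q_J$, then with overwhelming probability
\[
|\langle\tau^J,X\rangle|\lesssim\frac{M^{10}}{R}\Big(RM^{-16}+N_J\sqrt{\ell d}\Big)=\eta+\frac{\eta\ell N_J}{R},
\]
where we used $\sqrt{\ell d}=\ell M^{-16}$. A tile meets at most two of the sets $Q_J$, so $\sum_JN_J\lesssim n/\ell$ by \eqref{eq:tiles}. Summing over $J$ completes the proof.
\end{proof}

\subsection{Long detours are rare}

Call a window $J$ \emph{bad} if some detour contains a crossing of $J\times\RR$ with all its vertices in $Q_J$.

\begin{lem}\label{lem:bad}
For each $R$ as above, the expected number of bad windows is $\lesssim\eta n/R$.
\end{lem}

\begin{proof}
Call column $j$ \emph{irregular} if $P_j$ is $(\ell,d)$-steep. By \eqref{eq:irregular}, on $\Omega_n$ the number of windows with more than $\eta R/100$ irregular columns is $\lesssim\eta n/R$. In view of Lemmas~\ref{lem:close} and~\ref{lem:far}, it suffices to prove the following on $\Omega_n$: if $J$ is bad, has at most $\eta R/100$ irregular columns and has at least $\eta R/4$ sealed blocks, then $F_J$ occurs.

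Let $\pi$ be the crossing that makes $J$ bad. Call a column $j\in J$ \emph{remote} if it is not irregular and $\pi$ visits it at distance more than $3d$ from $P_j$. Let $E$ be the set of columns in $J$ that are irregular or remote.

For each block $i$ in $J$, the path $\pi$ contains a crossing of that block. If $i+m\notin E$, then $\|P^*_{i+m}-P_{i+m}\|<d$. The crossing therefore belongs to $\cQ_i$ unless $i\in E$, or $i+m\in E$, or more than $m/2$ columns of the block are in $E$. These exceptions concern at most $|E|+|E|+3|E|$ blocks. By \eqref{eq:sealed} they include all sealed blocks. Hence $|E|\ge\eta R/20$, and at least $\eta R/25$ columns are remote.

Let $j$ be remote, and let $z\in\pi$ lie in column $j$ with $\|z-P_j\|>3d$. Let $z'$ belong to a tile that contains a vertex within distance $\lambda$ of $z$. Then
\[
|z_1'-j|\le\lambda+\ell/2\le\ell\qquad\text{and}\qquad|(z'-P_j)^\perp|\ge2d-3\lambda\ge d .
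\]
As $P_j$ is not $(\ell,d)$-steep, $z'\notin\gamma$. So no such tile is visited, and a subpath of $\pi$ of length $\lambda$ through $z$ lies in $W_J$. At least $\eta R/(75\lambda)$ remote columns are pairwise more than $2\lambda$ apart. They give disjoint subpaths, and $F_J$ occurs.
\end{proof}

Call $i\in\{0,\dots,n-1\}$ \emph{unstable} if some detour has endpoints $u,w$ with
\[
\|u-w\|\ge L/M\qquad\text{and}\qquad|u_1-i|\le\lambda\|u-w\| .
\]

\begin{lem}\label{lem:unstable}
The expected number of unstable $i$ is $\lesssim\eta n$.
\end{lem}

\begin{proof}
Work on $\Omega_n$, and let $r$ range over the powers of $2$ in $[L/M,Cn]$. Discard all $i\notin[\eta n,n-\eta n]$. Also discard all $i$ for which $P_i$ is $(4\lambda r,rM^{-34})$-steep for some $r$. By Lemma~\ref{lem:steep}, the number of discarded values is $\lesssim\eta n$.

Let $i$ be unstable and not discarded. Let $\pi$ be the detour in the definition, and choose $r$ with $r\le\|u-w\|<2r$. Both endpoints are within horizontal distance $4\lambda r$ of column $i$. Relabel them so that $u_1\le w_1$. Since $P_i$ is not steep, $|(w-u)^\perp|\le2rM^{-34}$. As $\|x\|\le4|x_1|+|x^\perp|$, it follows that $w_1-u_1\ge r/5$.

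If $r<ML^2$ then $4\lambda r<\eta n$, so $[u_1,w_1]\subset[0,n]$. Otherwise, by \eqref{eq:range}, the part of $[u_1,w_1]$ outside $[0,n]$ has length at most $r/20$. In both cases $[u_1,w_1]$ contains a window $J$ of length $R=r/16$, and $\pi$ contains a crossing of $J\times\RR$.

By (B4), $|\pi|\le Cr$. For $z\in\pi$ we have $T(u,z)+T(z,w)\le T(u,w)+2\lambda K$. By (B2), \eqref{eq:D} and \eqref{eq:D2},
\[
\delta|(z-u)^\perp|\le D(z-u)+D(w-z)\le D(w-u)+2\lambda K+C\lambda\sqrt r\le CrM^{-34}.
\]
If $j$ is the left endpoint of $J$, then $|(u-P_j)^\perp|\le2rM^{-34}$, again because $P_i$ is not steep. Hence $|(z-P_j)^\perp|\le CrM^{-33}\le RM^{-32}$, and $J$ is bad.

A bad window of length $R$ arises in this way from at most $C\lambda R$ values of $i$. Apply Lemma~\ref{lem:bad} and sum over the $O(\log n)$ values of $R$.
\end{proof}

\subsection{Shearing the lattice}

Put $g(j):=\EE T(0,(n,j))$. The increments of $g$ are bounded by $\EE t_e$, and the interval $[nt_-,nt_+]$ has length $L^2/2$. Second differences telescope, so we can now fix $s$ with $s\pm1\in[nt_-,nt_+]$ and
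\begin{equation}\label{eq:s}
g(s+1)+g(s-1)-2g(s)\le C/L^2 .
\end{equation}

Let $S\subset\{0,\dots,n-1\}$ and $\sigma\in\{-1,1\}$. Define a graph $\ZZ^2_{S,\sigma}$ on the vertex set $\ZZ^2$ as follows. For all $i\in S$ and $j\in\ZZ$, replace the horizontal edge $\{(i,j),(i+1,j)\}$ by the \emph{slanted} edge $\{(i,j),(i+1,j+\sigma)\}$, with the same weight. Let $T_{S,\sigma}$ be the passage time from $0$ to $v$ in this graph. The map
\[
x\mapsto\big(x_1,\ x_2-\sigma\,|S\cap(-\infty,x_1)|\big)
\]
is an isomorphism onto the square lattice, and it carries the weights to independent weights with law $G$. Therefore
\begin{equation}\label{eq:shear}
\EE T_{S,\sigma}=g(s-\sigma|S|).
\end{equation}

Fix $\sigma$. Let $\gamma^i$ be the geodesic from $0$ to $v$ in $\ZZ^2_{\{i\},\sigma}$. Let $N_i$ and $N_i'$ be the numbers of edges of $\gamma$ and of $\gamma^i$, respectively, between columns $i$ and $i+1$. Let $\Omega^*$ be the event that $\Omega_n$ holds for the original weights and for their images under the $n$ isomorphisms with $S=\{i\}$. It has overwhelming probability.

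A horizontal edge between columns $i$ and $i+1$ can be replaced by the corresponding slanted edge together with one vertical edge in column $i+1$, and conversely. We call this \emph{rerouting}. By (B1), on $\Omega^*$,
\begin{equation}\label{eq:reroute}
-\lambda N_i'\le T(\gamma^i)-T(\gamma)\le\lambda N_i .
\end{equation}

If $N_i>K$, then the left endpoints of these $N_i$ edges are all $(K/2,K/2)$-steep. Also, $N_i'$ has the law of $N_i$ for the endpoint $(n,s-\sigma)$. Lemma~\ref{lem:steep}, applied to both endpoints, gives
\begin{equation}\label{eq:N}
\sum_{i=0}^{n-1}\EE\Big[\big(N_i\ind_{N_i>K}+N_i'\ind_{N_i'>K}\big)\ind_{\Omega^*}\Big]\lesssim n\left(\frac{M^2}K+\frac1L\right)\lesssim\frac n{M^2}.
\end{equation}
Call $i$ \emph{good} if it is not unstable and $N_i,N_i'\le K$.

\begin{lem}\label{lem:local}
Almost surely on $\Omega^*$, if $i$ is good then $\gamma\triangle\gamma^i$ lies within distance $L/3$ of column $i$.
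\end{lem}

\begin{proof}
Reroute $\gamma^i$ to obtain a walk $\gamma'$ in the square lattice. By \eqref{eq:reroute}, $T(\gamma')\le T(0,v)+2\lambda K$. Hence every subwalk of $\gamma'$ exceeds the passage time between its endpoints by at most $2\lambda K$. Split $\gamma'$ into pieces at its visits to vertices of $\gamma$.

Suppose that $e\in\gamma\triangle\gamma^i$ has an endpoint at distance more than $L/3$ from column $i$. Then there is a piece $\pi$, from $u\in\gamma$ to $w\in\gamma$, which shares no edge with $\gamma$ and satisfies $e\in\pi\cup\gamma(u,w)$. Indeed, if $e\in\gamma^i$, take the piece containing $e$. If $e\in\gamma$, then $e\notin\gamma'$, and we take a piece joining the two components of $\gamma\setminus\{e\}$.

The set $\pi\cup\gamma(u,w)$ must meet column $i+1$. Otherwise $\pi$ is a subpath of $\gamma^i$, and both $\pi$ and $\gamma(u,w)$ are paths in both graphs. Each is a geodesic in one of the graphs, so their passage times agree. For distinct paths this has probability zero.

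Every vertex $z$ of $\pi\cup\gamma(u,w)$ has $T(u,z)\le T(u,w)+2\lambda K$. By (B2), $\|z-u\|\le C(\|u-w\|+\lambda K+\lambda^2)$. Apply this to the endpoints of $e$ and to a vertex in column $i+1$. We get $\|u-w\|\ge cL$ and $|u_1-i|\le C\|u-w\|$. Erasing the loops of $\pi$ yields a detour which makes $i$ unstable, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corner}]
Let $S$ be one of the $L$ residue classes modulo $L$ in $\{0,\dots,n-1\}$, so that $|S|=L^2$. Work on $\Omega^*$. For $i\in S$ we define an edge set $\Gamma_i$ in $\ZZ^2_{\{i\},\sigma}$. If $i$ is good, let $\Gamma_i:=\gamma^i$. Otherwise, reroute $\gamma$ and let $\Gamma_i$ be the set of edges traversed an odd number of times. In the second case, by \eqref{eq:reroute}, the total weight of $\Gamma_i$ satisfies
\[
T(\Gamma_i)\le T(\gamma)+\lambda N_i\le T(\gamma^i)+\lambda(N_i+N_i').
\]
So in both cases $T(\Gamma_i)\le T(\gamma^i)+2\lambda Y_i$, where
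\[
Y_i:=K\ind_{i\text{ unstable}}+N_i\ind_{N_i>K}+N_i'\ind_{N_i'>K}.
\]

The vertices of odd degree in $\Gamma_i$ are exactly $0$ and $v$, so all degrees in $\gamma\triangle\Gamma_i$ are even. By Lemma~\ref{lem:local}, $\gamma\triangle\Gamma_i$ lies within distance $L/3$ of column $i$. These sets are thus disjoint for different $i\in S$. It follows that
\[
\Gamma:=\gamma\,\triangle\bigcup_{i\in S}(\gamma\triangle\Gamma_i)
\]
is an edge set of $\ZZ^2_{S,\sigma}$ whose vertices of odd degree are $0$ and $v$. In particular, it contains a path from $0$ to $v$. Therefore
\[
T_{S,\sigma}-T(\gamma)\le\sum_{i\in S}\big(T(\Gamma_i)-T(\gamma)\big)\le\sum_{i\in S}\big(T(\gamma^i)-T(\gamma)\big)+2\lambda\sum_{i\in S}Y_i .
\]

Take expectations on $\Omega^*$. The passage times have polynomially bounded second moments, so the complement of $\Omega^*$ contributes $o(1)$ to them in total. By Lemma~\ref{lem:unstable} and \eqref{eq:N},
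\[
\sum_{i=0}^{n-1}\EE[Y_i\ind_{\Omega^*}]\lesssim K\eta n+\frac{n}{M^2}\lesssim\frac n{M^2}.
\]
Average over the $L$ choices of $S$ and add the inequalities for $\sigma=1$ and $\sigma=-1$. By \eqref{eq:shear} and \eqref{eq:s},
\[
g(s+L^2)+g(s-L^2)-2g(s)\lesssim1+\frac{n}{LM^2}\lesssim\frac{L^2}{M^2}.
\]
On the other hand, $\mu-D$ is linear. By \eqref{eq:alex} and \eqref{eq:D}, the left side is at least
\[
D(n,s+L^2)+D(n,s-L^2)-2D(n,s)-C\sqrt n\log n\ \ge\ 2\delta L^2-\delta L^2-CL^{3/2}\log n\ \ge\ \frac{L^2}{2M}.
\]
Together these give $M\le C\log^CM$, which is false for large $M$.
\end{proof}

\end{document}
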